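\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\SDFP}{{\sf SDFP}}
\newcommand{\sdp}{{\sf sdp}}
\newcommand{\val}{{\sf val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Completeness of Matrix Completion, the Lov\'asz Number\\ and Universal Rigidity for Semidefinite Feasibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Positive semidefinite and Euclidean distance matrix completion are among the simplest instances of semidefinite feasibility, and their exact complexity is a long-standing question. We ask whether their structure makes them easier than the general problem, and we prove that it does not. Both are equivalent to semidefinite feasibility under polynomial-time many-one reductions. So are deciding whether the Lov\'asz number of a graph is at most $3$, comparing the Goemans--Williamson bound of an unweighted graph with a given number, deciding whether a quartic form is a sum of squares, and testing whether a framework on the line is universally rigid. The proof uses a chain of $2\times2$ matrix inequalities that performs repeated squaring, and it encodes the resulting compact slice of the semidefinite cone by the triangles of a graph. The same chain yields graphs on $n$ vertices whose Lov\'asz number exceeds $3$ by a positive amount of at most $2^{-2^{\Omega(n)}}$.
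\end{abstract}

\section{Introduction}

The semidefinite feasibility problem ($\SDFP$) asks whether a linear matrix inequality (LMI) with rational data has a real solution. Well-conditioned instances can be solved approximately in polynomial time, but the exact problem is not known to lie in P, or even in NP. It reduces to its own complement \cite{Ram97}. It is at least as hard as comparing numbers given by arithmetic circuits \cite{TV08}, a problem known as PosSLP \cite{ABKM09}, and at least as hard as solving simple stochastic games \cite{BLS24}.

Two special cases have received particular attention: whether a partial matrix can be completed to a positive semidefinite (PSD) matrix, and whether it can be completed to a Euclidean distance matrix. Laurent \cite{Lau00} solved both in polynomial time for graphs of bounded minimum fill-in, and left their general complexity open; see also \cite{ELV13,LL18}. When the rank or dimension is prescribed, the problems are NP-hard \cite{Saxe79,ELV13}, and realizing distances in the plane is complete for the existential theory of the reals \cite{Sch13}. Those results rely on the nonconvex rank constraint. Without it, the best lower bound that we know comes from cycles, whose distance completion compares a sum of square roots with an integer.

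The same gap appears for other classical semidefinite programs. The Lov\'asz number \cite{Lov79} and the Goemans--Williamson bound for max-cut \cite{GW95} can be approximated to any polynomial number of digits, which does not tell us whether they exceed a given threshold. Universal rigidity of a bar framework has been characterized through stress matrices \cite{GT14,CG15}, but the complexity of testing it is open even on the line \cite{JN15}. This leads to the question studied here: is any of these structured problems easier than $\SDFP$ itself?

In linear programming, some special problems are known to be as hard as the general one \cite{Itai78,PW19}. For the semidefinite problems above there are two obstacles to such a result. Their feasible sets of Gram matrices are bounded by a prescribed diagonal, while the solutions of a general LMI can be doubly exponentially large. Moreover, an unweighted graph has no numerical data in which to store coefficients. A hint that the structure is weaker than it looks is Tanigawa's theorem that the singularity degree of PSD completion is unbounded \cite{Tan17}.

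Our starting point is the work of Chen, Ma and Sun \cite{CMS25}. They arrange $2\times2$ blocks in a chain, so that each block doubles an exponent, and obtain slices of the PSD cone whose metric projections have no fixed order of semismoothness. Such chains go back to an example of Khachiyan; see \cite{Ram97,PT24}. We use the chain to shrink an arbitrary LMI into a bounded one without leaving the class of convex problems. The corresponding rescaling for nonconvex polynomial systems is standard \cite{SS17}. Our main step is then to express any bounded system of the resulting kind through the single relation ``three unit vectors sum to zero''. Two further ingredients are borrowed: the braced parallelogram from the theory of linkages \cite{KM02}, and the link between even quartic forms and semidefinite bounds for graphs \cite{Par00,dKP02}.

We prove that all the problems mentioned above, together with the recognition of quartic sums of squares, are polynomial-time equivalent to $\SDFP$. This determines their complexity up to polynomial-time reductions. It does not decide whether they are in P or in NP; it shows that each of those questions is the same as the corresponding question for semidefinite programming in general.

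\section{Notation and preliminaries}

We write $S^n$ for the real symmetric $n\times n$ matrices and $X\succeq0$ when $X$ is PSD. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the spectral norm of a matrix. Unless a dimension is specified, vectors lie in a Euclidean space of arbitrary finite dimension, which we may enlarge at any time. All graphs are simple. A \emph{reduction} is a polynomial-time many-one reduction in the bit model.

\subsection{Semidefinite feasibility}

\begin{definition}
An instance of $\SDFP$ consists of integer matrices $A_0,\dots,A_m\in S^n$. It is \emph{feasible} if $A_0+x_1A_1+\dots+x_mA_m\succeq0$ for some $x\in\R^m$. A decision problem is \emph{SDP-complete} if it reduces to $\SDFP$ and $\SDFP$ reduces to it.
\end{definition}

Any finite system of rational LMIs and linear constraints can be put in this form by taking direct sums and clearing denominators. We denote the encoding length of an instance by $L\ge2$. Thus $n\le L$, $m+1\le L$, and all entries have absolute value less than $2^L$. We need two known results. The first is a weak form of the bound of Porkolab and Khachiyan.

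\begin{lemma}[\cite{PK97}]\label{lem:ball}
There is an absolute integer $c\ge1$ such that every feasible instance of length $L$ has a solution with $|x_i|\le 2^{2^{L^c}}$ for all $i$.
\end{lemma}

\begin{lemma}[Ramana's theorem of the alternative \cite{Ram97}]\label{lem:ramana}
From an instance of $\SDFP$ one can construct in polynomial time a second instance that is feasible if and only if the first is infeasible.
\end{lemma}

\subsection{Six structured problems}

Let $G=(V,E)$ be a graph with at least one edge. The Lov\'asz number of the complement of $G$, denoted by $\bar\vartheta(G)$, is the least $\kappa>1$ for which there are unit vectors $(v_a)_{a\in V}$ with $\ip{v_a}{v_b}=-1/(\kappa-1)$ for all $ab\in E$ \cite{KMS98}. The graph is \emph{vector $3$-colorable} if there are unit vectors with $\ip{v_a}{v_b}\le-1/2$ for all $ab\in E$. The Goemans--Williamson bound is
\[
\sdp(G):=\max\Big\{\sum_{ab\in E}\tfrac12\big(1-\ip{v_a}{v_b}\big)\ \Big|\ \|v_a\|=1\ \ \forall a\in V\Big\}.
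\]

A \emph{framework} in $\R^d$ is a graph, whose vertices and edges are called joints and bars, together with a map $p$ from the joints to $\R^d$. A placement $q$ of the joints in any Euclidean space is \emph{equivalent} to $p$ if it gives every bar the same length as $p$. The framework is \emph{universally rigid} if every equivalent placement preserves the distances between all pairs of joints.

We consider the following problems.
\begin{enumerate}[label=(P\arabic*)]
\item Given a partial symmetric rational matrix, decide whether it has a PSD completion.
\item Given rational squared distances for some pairs of points, decide whether they can be realized in some Euclidean space.
\item For a fixed integer $k\ge3$: given $G$, decide whether $\bar\vartheta(G)\le k$.
\item Given $G$ and a rational $\gamma$, decide whether $\sdp(G)\ge\gamma$.
\item Given a quartic form with rational coefficients, decide whether it is a sum of squares of real quadratic forms.
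\item For a fixed $d\ge1$: given a framework in $\R^d$ with rational coordinates, decide whether it is universally rigid.
\end{enumerate}

\begin{lemma}\label{lem:member}
Each of {\rm(P1)--(P6)}, and vector $3$-colorability, reduces to $\SDFP$.
\end{lemma}

\begin{proof}
Apart from (P6), each problem asks for a PSD Gram matrix of polynomial order that satisfies rational linear constraints. In (P3) we may prescribe the value $-1/(k-1)$ on the edges, because a Gram matrix for $\kappa\le k$ can be mixed with the identity.

For (P6), put $\Delta_{ij}(X):=X_{ii}+X_{jj}-2X_{ij}-\|p(i)-p(j)\|^2$. For each pair of joints $i,j$ and each sign, consider the following system in $(X,s)$:
\[
X\succeq0,\qquad \Delta_{ab}(X)=0\ \text{ for all bars }ab,\qquad
\begin{pmatrix}\pm\Delta_{ij}(X)&1\\1&s\end{pmatrix}\succeq0 .
\]
It is feasible exactly when some equivalent placement increases, respectively decreases, the distance between $i$ and $j$. So the framework is universally rigid if and only if all these systems are infeasible. Apply Lemma~\ref{lem:ramana} to each of them and take the direct sum, with disjoint variables.
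\end{proof}

\subsection{Elementary systems}

Our reductions pass through a bounded normal form that has no coefficients.

\begin{definition}
An \emph{elementary system} has finitely many variables, each ranging over $[-1,1]$, and finitely many constraints of the forms
\[
\text{(E1)}\ \ z=1,\qquad\quad \text{(E2)}\ \ z+z'=z'',\qquad\quad \text{(E3)}\ \ \|Z\|\le1,
\]
where $Z$ is a square array of variables. A variable may occur several times in one constraint. The \emph{size} of the system is the number of variables plus the number of their occurrences.
\end{definition}

By (E1) and (E2), an elementary system can define the constants $1$, $0$ and $1/2$. It can also define sums and differences, provided that they lie in $[-1,1]$. For symmetric $M$ we have
\begin{equation}\label{eq:contraction}
\|I-M\|\le1\iff 0\preceq M\preceq 2I .
\end{equation}
Hence the following chain, a bounded version of the one in \cite{CMS25}, can be written as an elementary system $\mathcal C_N$ of size $O(N)$:
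\begin{equation}\label{eq:chain}
y_0=\frac12,\qquad 0\preceq\begin{pmatrix}1&y_{i-1}\\y_{i-1}&y_i\end{pmatrix}\preceq2I\quad(i=1,\dots,N).
\end{equation}
Every solution satisfies $y_i\ge y_{i-1}^2$, and therefore $y_N\ge2^{-2^N}$. The choice $y_i=2^{-2^i}$ is a solution, because each block then has the eigenvalues $0$ and $1+y_{i-1}^2\le2$.

\begin{lemma}\label{lem:elementary}
$\SDFP$ reduces to the solvability of elementary systems.
\end{lemma}

\begin{proof}
Let $A_0,\dots,A_m$ be an instance of length $L$, and set $N:=L^c+2$ with $c$ as in Lemma~\ref{lem:ball}. Start from $\mathcal C_N$, put $\xi_0:=y_N$, and add variables $\xi_1,\dots,\xi_m$. Introduce the multiples $2^j\xi_i$, $0\le j<L$, by repeated doubling. Following the binary expansions of the data, define the entries of
\[
M:=\xi_0A_0+\xi_1A_1+\dots+\xi_mA_m
\]
by additions and subtractions. Every variable introduced in this way is a combination $\sum_i e_i\xi_i$ with integers $|e_i|<2^L$. Finally, define the entries of $I-M$ and impose $\|I-M\|\le1$. The system can be written down in polynomial time.

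If it has a solution, then $\xi_0>0$ by the chain and $M\succeq0$ by \eqref{eq:contraction}. So $x_i=\xi_i/\xi_0$ solves the given instance.

Conversely, let $x$ be a solution as in Lemma~\ref{lem:ball}. Take $y_i=2^{-2^i}$ and $\xi_i=y_Nx_i$ for $i\ge1$. For $0\le i\le m$,
\[
|\xi_i|\le 2^{-2^N+2^{L^c}}=2^{-3\cdot2^{L^c}}\le2^{-3L}.
\]
Each combination $\sum_ie_i\xi_i$ therefore has absolute value at most $(m+1)2^{-2L}\le1/n$. In particular $\|M\|\le1$. Since $M\succeq0$, we get $\|I-M\|\le1$, and the entries of $I-M$ lie in $[-1,1]$. All variables are thus within their range, and all constraints hold.
\end{proof}

\section{A universal family of graphs}

In this section we encode elementary systems by graphs, and then express the resulting property of a graph through each of (P1)--(P6).

A \emph{triangle graph} is a graph with at least one edge, together with a partition of its edge set into triangles, called \emph{blocks}. An assignment of unit vectors to its vertices is \emph{balanced} if the three vectors of every block sum to zero. The graph is \emph{balanced} if it has such an assignment.

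Let $H$ be the graph whose $20$ vertices are the ordered pairs $ij$ of distinct elements of $\{1,\dots,5\}$, and whose blocks are the triples $\{ij,jk,ki\}$ with $i,j,k$ distinct. Two vertices of a block determine the third, so $H$ is a triangle graph. The vertex $12$ is adjacent neither to $21$ nor to $34$.

\begin{lemma}\label{lem:H}
Every balanced assignment of $H$ satisfies $v_{21}=-v_{12}$ and $\ip{v_{12}}{v_{34}}=0$. Conversely, any unit vector placed at $12$, and any orthonormal pair placed at $12$ and $34$, extends to a balanced assignment.
\end{lemma}

\begin{proof}
Put $s_{ij}=s_{ji}:=v_{ij}+v_{ji}$. Adding the two blocks on a triple $\{i,j,k\}$ gives
\[
s_{ij}+s_{jk}+s_{ik}=0 .
\]
For distinct $i,j,k,l$, add these equations for $\{i,j,k\}$ and $\{i,j,l\}$, and subtract those for $\{i,k,l\}$ and $\{j,k,l\}$. The result is $s_{ij}=s_{kl}$. The disjointness graph on the pairs of a $5$-set is the Petersen graph, which is connected. So all $s_{ij}$ are equal, and hence zero.

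Set $p_5:=0$ and $p_i:=v_{i5}$ for $i\le 4$. The block equations now give $v_{ij}=p_i-p_j$ for all $i\ne j$. The points $p_i$ are therefore at mutual distance $1$, and
\[
2\ip{v_{12}}{v_{34}}=\|p_1-p_4\|^2+\|p_2-p_3\|^2-\|p_1-p_3\|^2-\|p_2-p_4\|^2=0 .
\]

For the converse, $v_{ij}=(e_i-e_j)/\sqrt2\in\R^5$ is a balanced assignment. A linear isometry into a sufficiently large space moves $v_{12}$, or the pair $(v_{12},v_{34})$, to the prescribed position.
\end{proof}

A \emph{vector system} consists of finitely many symbols, to be interpreted as unit vectors, and finitely many relations of the forms
\[
\pm a\pm b\pm c=0,\qquad\quad \ip ab=0 ,
\]
where the two symbols in a relation of the second form are distinct. Its size is the number of symbols and relations.

\begin{lemma}\label{lem:graph}
From a vector system of size $s\ge1$ one can construct in polynomial time a triangle graph with $O(s)$ vertices and edges that has the symbols among its vertices. The restrictions of its balanced assignments to the symbols are exactly the solutions of the system.
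\end{lemma}

\begin{proof}
To \emph{oppose} two distinct vertices, we attach a new copy of $H$ and identify them with $12$ and $21$. For each symbol $a$, create two vertices $a$ and $a^-$ and oppose them; they represent the terms $+a$ and $-a$. For each relation $\ip ab=0$, attach a new copy of $H$ with $12$ and $34$ identified with $a$ and $b$. For each three-term relation, create a block on three new vertices, and oppose them to the vertices that represent the three terms.

Each copy of $H$ is attached at two nonadjacent vertices, so each of its edges has an endpoint that belongs to this copy alone. The blocks are therefore edge-disjoint.

By Lemma~\ref{lem:H}, a balanced assignment gives opposite vectors to opposed vertices and satisfies the orthogonality relations. Each new block carries the negatives of the three terms of its relation, so that relation holds as well. Conversely, a solution of the system determines the vectors at all attachment vertices, and Lemma~\ref{lem:H} extends it to each copy of $H$ separately.
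\end{proof}

We store real numbers as inner products. A \emph{register} is a pair $R=(a,b)$ of signed symbols, possibly equal. Its value is $\val(R):=\ip ab$, and we write $-R:=(-a,b)$. A \emph{new register} consists of two new symbols. A \emph{null register} is a new register with the relation $\ip ab=0$.

\begin{lemma}\label{lem:sum}
Let $R_1,\dots,R_4$ be registers, which may share symbols. One can add $O(1)$ new symbols and relations such that an assignment of unit vectors to the old symbols extends to a solution of the new relations if and only if $\sum_{i=1}^4\val(R_i)=0$.
\end{lemma}

\begin{proof}
First suppose that no symbol occurs in two of the registers $R_i=(a_i,b_i)$. We define a set of relations $\Gamma(R_1,\dots,R_4)$. It requires every symbol of $R_i$ to be orthogonal to every symbol of $R_j$ whenever $i\ne j$. It also has new symbols $w_0,\dots,w_3,w_0',\dots,w_3'$ and the relations
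\[
w_{i-1}-a_i-w_i=0,\qquad w'_{i-1}-b_i-w'_i=0\quad(i=1,\dots,4),\qquad \ip{w_0}{w_0'}=0,
\]
where $w_4$ stands for $-w_0$ and $w_4'$ for $-w_0'$. Summation gives $2w_0=\sum_ia_i$ and $2w_0'=\sum_ib_i$. So every solution satisfies
\begin{equation}\label{eq:sum}
\sum_{i=1}^4\val(R_i)=4\ip{w_0}{w_0'}=0 .
\end{equation}
Conversely, suppose that the four registers span mutually orthogonal subspaces and that their values sum to zero. Then $a_1,\dots,a_4$ are orthonormal, so
\[
w_j:=\frac12\Big(\sum_{i>j}a_i-\sum_{i\le j}a_i\Big)
\]
is a unit vector for each $j$. Defining $w_j'$ in the same way from the $b_i$ gives a solution of $\Gamma$.

In the general case, take new registers $R_i'$ and null registers $O_i,O_i'$, and impose
\[
\Gamma(R_i,-R_i',O_i,O_i')\quad(i=1,\dots,4),\qquad\quad\Gamma(R_1',R_2',R_3',R_4').
\]
By \eqref{eq:sum}, these relations force $\val(R_i')=\val(R_i)$ and $\sum_i\val(R_i)=0$. Conversely, suppose that this sum is zero. Place each of the twelve added registers in a new plane orthogonal to all previous vectors, with $\val(R_i')=\val(R_i)$ and $\val(O_i)=\val(O_i')=0$. By the first part, all five copies of $\Gamma$ can then be solved.
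\end{proof}

By padding with null registers, Lemma~\ref{lem:sum} also applies to equations with fewer than four terms.

\begin{proposition}\label{prop:universal}
From an elementary system of size $s\ge1$ one can construct in polynomial time a triangle graph $G$ with $O(s)$ vertices and edges, and two distinct vertices $a_z,b_z$ for each variable $z$, such that the solution set of the system equals
\[
\big\{(\ip{v_{a_z}}{v_{b_z}})_z\ \big|\ v\text{ is a balanced assignment of }G\big\}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:graph}, it suffices to construct a vector system with this property. Give each variable $z$ a new register $R_z=(a_z,b_z)$. The values of these registers range independently over $[-1,1]$. Using Lemma~\ref{lem:sum}, express $z=1$ as $\val(R_z)-\val(a_z,a_z)=0$, and express $z+z'=z''$ as $\val(R_z)+\val(R_{z'})-\val(R_{z''})=0$.

For a constraint $\|Z\|\le1$ of order $n$, take new symbols $g_1,\dots,g_n,h_1,\dots,h_n$. Require the $g_i$ to be mutually orthogonal, and likewise the $h_j$. Using Lemma~\ref{lem:sum}, impose $\val(g_i,h_j)=\val(R_{Z_{ij}})$ for all $i,j$. Such unit vectors exist if and only if
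\[
\begin{pmatrix}I&Z\\Z^\top&I\end{pmatrix}\succeq0,
\]
that is, if and only if $\|Z\|\le1$. This uses $O(n^2)$ symbols and relations.

Different constraints share only the symbols of the registers $R_z$. Hence an assignment to these symbols extends to a solution exactly when the values satisfy all constraints.
\end{proof}

We next translate balance into the first five problems.

\begin{lemma}\label{lem:five}
For a triangle graph $G=(V,E)$, the following are equivalent.
\begin{enumerate}[label={\rm(\alph*)}]
\item $G$ is balanced.
\item $\bar\vartheta(G)\le3$.
\item $G$ is vector $3$-colorable.
\item The partial matrix with $2$ on the diagonal and $-1$ on the edges has a PSD completion.
\item There are points $O$ and $a',a''$ $(a\in V)$ with $\|a'-O\|=3$, $\|a''-O\|=5$ and $\|a''-a'\|=2$ for all $a\in V$, and $\|a'-b''\|=7$ for all $ab\in E$.
\item $\sdp(G)\ge\frac34|E|$.
\item The form $F_G:=\sum_{a,b\in V}C_{ab}x_a^2x_b^2$ is a sum of squares, where $C_{ab}=-1$ if $ab\in E$ and $C_{ab}=2$ otherwise.
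\end{enumerate}
\end{lemma}

\begin{proof}
For unit vectors,
\begin{equation}\label{eq:three}
\|v_a+v_b+v_c\|^2=3+2\big(\ip{v_a}{v_b}+\ip{v_b}{v_c}+\ip{v_c}{v_a}\big).
\end{equation}
In a balanced assignment, $\|v_a+v_b\|=1$ on every edge, so
\begin{equation}\label{eq:half}
\ip{v_a}{v_b}=-\tfrac12\qquad\forall\,ab\in E .
\end{equation}
The existence of unit vectors satisfying \eqref{eq:half} implies (b), and (b) implies (c). By \eqref{eq:three}, (c) implies (a). So (a), (b), (c) and the solvability of \eqref{eq:half} are equivalent.

Statement (d) restates \eqref{eq:half} for twice the Gram matrix. In (e), the first three conditions say that $a'=O+3v_a$ and $a''=O+5v_a$ for a unit vector $v_a$. The last one then reads $34-30\ip{v_a}{v_b}=49$, which is \eqref{eq:half} again. For (f), summing \eqref{eq:three} over the blocks gives
\[
\sum_{ab\in E}\tfrac12\big(1-\ip{v_a}{v_b}\big)=\frac34|E|-\frac14\sum_{\text{blocks }abc}\|v_a+v_b+v_c\|^2 ,
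\]
so (f) is equivalent to (a).

The argument for (g) is that of \cite{Par00,dKP02}. If $P$ is a completion as in (d), then $C-P$ has nonnegative entries, and
\[
F_G=\sum_{a,b}P_{ab}x_a^2x_b^2+\sum_{a,b}(C_{ab}-P_{ab})(x_ax_b)^2
\]
is a sum of squares. Conversely, average a sum-of-squares representation of $F_G$ over all sign changes of the variables. This gives
\[
F_G=\sum_j\Big(\sum_a\alpha_{ja}x_a^2\Big)^2+\sum_{a<b}\nu_{ab}x_a^2x_b^2,\qquad\nu_{ab}\ge0 .
\]
By comparing coefficients, the vectors $\alpha_a:=(\alpha_{ja})_j$ satisfy $\|\alpha_a\|^2=2$, and $\ip{\alpha_a}{\alpha_b}\le-1$ on the edges. This proves (c).
\end{proof}

Universal rigidity requires one more construction. The input must contain a known solution, and this solution must lie on a line.

\begin{lemma}\label{lem:line}
From a triangle graph $G=(V,E)$ one can construct in polynomial time a framework in $\R^1$ that is universally rigid if and only if $G$ is not balanced. Its joints are at distinct integers of size $O(|V|+|E|)$.
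\end{lemma}

\begin{proof}
\emph{Step 1: a system with a trivial solution.} Let $J:=V\cup\{\bar a\mid a\in V\}$ and fix $o\in V$. Consider the following equations for unit vectors $(u_i)_{i\in J}$:
\begin{equation}\label{eq:pent}
\begin{aligned}
2u_a+2u_{\bar a}-u_o-2u_{\bar o}-u_o&=0&&\text{for all }a\in V\setminus\{o\},\\
2u_a+2u_b+2u_c-3u_o-3u_{\bar o}&=0&&\text{for all blocks }abc .
\end{aligned}
\end{equation}
They hold whenever all $u_i$ are equal. We claim that they have a solution whose vectors are not all equal if and only if $G$ is balanced.

A balanced assignment $v$ gives such a solution, namely $u_a=v_a$ and $u_{\bar a}=-v_a$. Conversely, take a solution and put $z:=(u_o+u_{\bar o})/2$. Then $u_a+u_{\bar a}=2z$ for every $a$, so
\[
4\ip{u_a-z}{z}=\|u_a\|^2-\|u_{\bar a}\|^2=0 .
\]
Hence $\|u_a-z\|^2=1-\|z\|^2=:\rho^2$ does not depend on $a$. If $\rho=0$, all $u_i$ equal $z$. Otherwise $v_a:=(u_a-z)/\rho$ is a balanced assignment, by the second line of \eqref{eq:pent}. This proves the claim.

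Write each equation of \eqref{eq:pent}, in the displayed order, as $\sum_{k=1}^5c_ku_{i_k}=0$. The partial sums of the coefficients are $0,2,4,3,1,0$ in the first line and $0,2,4,6,3,0$ in the second. In both cases the first five are distinct.

\emph{Step 2: the framework.} We label each joint by a formal linear combination of the $u_i$. Its position $p$ on the line is the sum of the coefficients of its label.

Start with a joint $O$ labelled $0$, joints $B_i$ labelled $\beta_iu_i$ for $i\in J$, and the bars $OB_i$. Here the $\beta_i$ are the integers $1,\dots,|J|$. For each equation $\sum_kc_ku_{i_k}=0$, do the following.
\begin{enumerate}[label=(\roman*)]
\item Choose a positive integer $\lambda$. Put $P_0=P_5:=O$, and add joints $P_k$ labelled $\lambda\sum_{l\le k}c_lu_{i_l}$ for $k=1,\dots,4$. Add the five bars $P_{k-1}P_k$.
\item For each $k=1,\dots,5$ in turn, choose a positive integer $\mu$ and build a ladder as follows. For $0\le l\le k-1$, add new joints $Q_l$ and $Q_l'$ whose labels are that of $P_l$ plus $\mu u_{i_k}$ and plus $2\mu u_{i_k}$, respectively, and join $P_l,Q_l,Q_l'$ pairwise. For $1\le l\le k-1$, add the bars $Q_{l-1}Q_l$ and $Q'_{l-1}Q'_l$. Finally, add the bars $B_{i_k}Q_0$ and $P_kQ_{k-1}$.
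\end{enumerate}
Each parameter $\lambda$ or $\mu$ is chosen as the least positive integer that keeps all positions distinct. A choice places at most ten joints, whose positions are distinct nonconstant affine functions of the parameter. If $W$ joints are already present, at most $10W+45$ values are excluded. All parameters and positions are therefore $O(|V|+|E|)$.

\emph{Step 3: the equivalent placements.} Let $(u_i)$ solve \eqref{eq:pent}, and place each joint at the value of its label. Every bar is then a scalar multiple of a single $u_i$, and the scalar is the difference of the two positions on the line. For the bars $P_4P_5$ and $P_5Q_4$ this uses the equation itself. So this placement is equivalent to $p$.

Conversely, let $q$ be equivalent to $p$, translated so that $q(O)=0$. Put $u_i:=q(B_i)/\beta_i$, a unit vector. Three pairwise joined joints form a triangle congruent to their collinear positions under $p$, so they satisfy the same affine relation under $q$ as under $p$.

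Consider the ladder for an index $k$. The triangle $OB_{i_k}Q_0$ gives $q(Q_0)=\mu u_{i_k}$. The triangles $P_lQ_lQ_l'$ show that $q(Q_l)$ is the midpoint of $q(P_l)$ and $q(Q_l')$. Thus, among the three vectors
\[
q(P_l)-q(P_{l-1}),\qquad q(Q_l)-q(Q_{l-1}),\qquad q(Q_l')-q(Q'_{l-1}),
\]
the second is the average of the other two. All three have the same length, so they are equal by strict convexity of the Euclidean norm. By induction, $q(Q_l)-q(P_l)=\mu u_{i_k}$ for all $l\le k-1$. The triangle $P_{k-1}P_kQ_{k-1}$ now gives
\[
q(P_k)-q(P_{k-1})=\lambda c_ku_{i_k}.
\]
Summing over $k$ shows that $(u_i)$ solves \eqref{eq:pent}, and every joint lies at the value of its label.

If all $u_i$ are equal, then $q$ is congruent to $p$. If $u_i\ne u_j$, then $\|q(B_i)-q(B_j)\|>|\beta_i-\beta_j|$, so it is not. The lemma follows from Step 1.
\end{proof}

Combining these constructions gives the main theorem.

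\begin{theorem}\label{thm:main}
Problems {\rm(P1)--(P6)} and vector $3$-colorability are SDP-complete. They remain so under the following restrictions.
\begin{enumerate}[label={\rm(\roman*)}]
\item In {\rm(P1)}, all diagonal entries equal $2$ and all other specified entries equal $-1$.
\item In {\rm(P2)}, all specified distances lie in $\{2,3,5,7\}$.
\item In {\rm(P4)}, $\gamma=\frac34|E|$.
\item In {\rm(P5)}, the form is $\sum_{a,b}C_{ab}x_a^2x_b^2$ with all $C_{ab}\in\{2,-1\}$.
\item In {\rm(P6)}, the joints are distinct points that affinely span $\R^d$, with integer coordinates bounded linearly in the number of joints.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:member}, all the problems reduce to $\SDFP$. Lemma~\ref{lem:elementary} and Proposition~\ref{prop:universal} turn an instance of $\SDFP$ into a triangle graph $G$ that is balanced if and only if the instance is feasible. Lemma~\ref{lem:five} then gives the reductions to (P1), (P2), (P4), (P5), vector $3$-colorability, and (P3) with $k=3$.

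For $k>3$, join $G$ completely to a clique on $k-3$ new vertices. This adds $k-3$ isolated vertices to the complement. It increases $\bar\vartheta$ by exactly $k-3$, because the Lov\'asz number is additive over disjoint unions \cite{Knu94}.

For (P6) with $d=1$, first apply Lemma~\ref{lem:ramana}, then construct $G$, and then apply Lemma~\ref{lem:line}. The resulting framework is universally rigid if and only if the original instance is feasible.

For $d>1$, put this framework on the first coordinate axis. Add joints at $e_2,\dots,e_d$, joined to one another, to $O$ and to $B_o$. The new joints together with $O$ and $B_o$ form a complete graph, so their distances are preserved by every equivalent placement. If the original framework is universally rigid, each of its joints remains the same affine combination of $O$ and $B_o$, and the enlarged framework is universally rigid too. Otherwise, a noncongruent equivalent placement extends to the new joints by means of $d-1$ new orthogonal directions.
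\end{proof}

The known lower bounds for $\SDFP$ \cite{TV08,BLS24} and Lemma~\ref{lem:ramana} now transfer to all of these problems.

\begin{corollary}
Each problem in Theorem~\ref{thm:main} is PosSLP-hard and at least as hard as solving simple stochastic games. If one of them is in {\rm P}, then so are $\SDFP$ and all the others. If one of them is in {\rm NP} or in {\rm coNP}, then $\SDFP$ and all the others are in ${\rm NP}\cap{\rm coNP}$.
\end{corollary}

Since Proposition~\ref{prop:universal} has linear overhead, the chain also gives an unconditional statement. Rounding the Lov\'asz number up to the next integer can require exponentially many digits of it.

\begin{corollary}
For every $N\ge1$ there is a graph $G_N$ with $O(N)$ vertices and edges such that
\[
3<\bar\vartheta(G_N)\le3+10\cdot2^{-2^N}.
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:universal} to the chain $\mathcal C_N$, and let $a,b$ be the two vertices belonging to $y_N$. Obtain $G_N$ by attaching one more copy of $H$, with $12$ and $34$ identified with $a$ and $b$. In a balanced assignment of $G_N$, the inner product $\ip{v_a}{v_b}$ would be positive by \eqref{eq:chain} and zero by Lemma~\ref{lem:H}. So $G_N$ is not balanced, and $\bar\vartheta(G_N)>3$ by Lemma~\ref{lem:five}.

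Put $\delta:=2^{-2^N}$. Without the last copy of $H$, the graph has a balanced assignment with $\ip{v_a}{v_b}=\delta$. The unit vector $v':=(v_b-\delta v_a)/\sqrt{1-\delta^2}$ is orthogonal to $v_a$ and satisfies $\|v'-v_b\|\le2\delta$. Extend the pair $(v_a,v')$ to a balanced assignment of the last copy of $H$, but keep the vector $v_b$ at $b$.

The Gram matrix $X$ of the resulting assignment equals $-1/2$ on all edges, except on the six edges of the last copy that meet $b$. There the error is at most $2\delta$. The symmetric matrix $D$ of these errors satisfies $\|D\|\le2\sqrt6\,\delta\le5\delta$. Hence
\[
\frac{X-D+5\delta I}{1+5\delta}
\]
is PSD, has unit diagonal, and equals $-1/(2+10\delta)$ on every edge. Therefore $\bar\vartheta(G_N)\le3+10\delta$.
\end{proof}

\section{Conclusion}

We have shown that matrix completion, the Lov\'asz number, the max-cut relaxation, quartic sums of squares and universal rigidity each carry the full difficulty of exact semidefinite feasibility. Two questions suggested by the construction remain.

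\textbf{Question 1.} Completion is solvable in polynomial time for bounded minimum fill-in \cite{Lau00}, whereas our graphs have no restriction on their global structure. Does SDP-completeness persist for planar graphs? What is the exact complexity for graphs of bounded treewidth?

\textbf{Question 2.} The graphs $G_N$ are sparse, and each squaring uses a constant number of vertices. How small can a positive value of $\bar\vartheta(G)-3$ be on a graph with $n$ vertices? In particular, is it always at least $2^{-2^{O(n)}}$, or can dense graphs come closer?

\begin{thebibliography}{99}

\bibitem{ABKM09}
Allender, E., B\"urgisser, P., Kjeldgaard-Pedersen, J., Miltersen, P.B.:
On the complexity of numerical analysis.
SIAM J. Comput. \textbf{38}, 1987--2006 (2009)

\bibitem{BLS24}
Bodirsky, M., Loho, G., Skomra, M.:
Reducing stochastic games to semidefinite programming.
arXiv preprint (2024)

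\bibitem{CMS25}
Chen, R., Ma, J., Sun, D.F.:
On the $p$-order semismoothness of the metric projection onto slices of the positive semidefinite cone.
arXiv preprint (2025)

\bibitem{CG15}
Connelly, R., Gortler, S.J.:
Iterative universal rigidity.
Discrete Comput. Geom. \textbf{53}, 847--877 (2015)

\bibitem{dKP02}
de Klerk, E., Pasechnik, D.V.:
Approximation of the stability number of a graph via copositive programming.
SIAM J. Optim. \textbf{12}, 875--892 (2002)

\bibitem{ELV13}
E.-Nagy, M., Laurent, M., Varvitsiotis, A.:
Complexity of the positive semidefinite matrix completion problem with a rank constraint.
In: Discrete Geometry and Optimization, pp. 105--120. Springer (2013)

\bibitem{GW95}
Goemans, M.X., Williamson, D.P.:
Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming.
J. ACM \textbf{42}, 1115--1145 (1995)

\bibitem{GT14}
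Gortler, S.J., Thurston, D.P.:
Characterizing the universal rigidity of generic frameworks.
Discrete Comput. Geom. \textbf{51}, 1017--1037 (2014)

\bibitem{Itai78}
Itai, A.:
Two-commodity flow.
J. ACM \textbf{25}, 596--611 (1978)

\bibitem{JN15}
Jord\'an, T., Nguyen, V.-H.:
On universally rigid frameworks on the line.
Contrib. Discrete Math. \textbf{10}(2), 10--21 (2015)

\bibitem{KM02}
Kapovich, M., Millson, J.J.:
Universality theorems for configuration spaces of planar linkages.
Topology \textbf{41}, 1051--1107 (2002)

\bibitem{KMS98}
Karger, D., Motwani, R., Sudan, M.:
Approximate graph coloring by semidefinite programming.
J. ACM \textbf{45}, 246--265 (1998)

\bibitem{Knu94}
Knuth, D.E.:
The sandwich theorem.
Electron. J. Combin. \textbf{1}, A1 (1994)

\bibitem{Lau00}
Laurent, M.:
Polynomial instances of the positive semidefinite and Euclidean distance matrix completion problems.
SIAM J. Matrix Anal. Appl. \textbf{22}, 874--894 (2000)

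\bibitem{LL18}
Liberti, L., Lavor, C.:
Open research areas in distance geometry.
In: Open Problems in Optimization and Data Analysis, pp. 183--223. Springer (2018)

\bibitem{Lov79}
Lov\'asz, L.:
On the Shannon capacity of a graph.
IEEE Trans. Inform. Theory \textbf{25}, 1--7 (1979)

\bibitem{Par00}
Parrilo, P.A.:
Structured Semidefinite Programs and Semialgebraic Geometry Methods in Robustness and Optimization.
Ph.D. thesis, California Institute of Technology (2000)

\bibitem{PT24}
Pataki, G., Touzov, A.:
How do exponential size solutions arise in semidefinite programming?
SIAM J. Optim. \textbf{34}, 977--1005 (2024)

\bibitem{PK97}
Porkolab, L., Khachiyan, L.:
On the complexity of semidefinite programs.
J. Global Optim. \textbf{10}, 351--365 (1997)

\bibitem{PW19}
Pr\r{u}\v{s}a, D., Werner, T.:
Solving LP relaxations of some NP-hard problems is as hard as solving any linear program.
SIAM J. Optim. \textbf{29}, 1745--1771 (2019)

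\bibitem{Ram97}
Ramana, M.V.:
An exact duality theory for semidefinite programming and its complexity implications.
Math. Program. \textbf{77}, 129--162 (1997)

\bibitem{Saxe79}
Saxe, J.B.:
Embeddability of weighted graphs in $k$-space is strongly NP-hard.
In: Proc. 17th Allerton Conference on Communication, Control and Computing, pp. 480--489 (1979)

\bibitem{Sch13}
Schaefer, M.:
Realizability of graphs and linkages.
In: Thirty Essays on Geometric Graph Theory, pp. 461--482. Springer (2013)

\bibitem{SS17}
Schaefer, M., \v{S}tefankovi\v{c}, D.:
Fixed points, Nash equilibria, and the existential theory of the reals.
Theory Comput. Syst. \textbf{60}, 172--193 (2017)

\bibitem{Tan17}
Tanigawa, S.:
Singularity degree of the positive semidefinite matrix completion problem.
SIAM J. Optim. \textbf{27}, 986--1009 (2017)

\bibitem{TV08}
Tarasov, S.P., Vyalyi, M.N.:
Semidefinite programming and arithmetic circuit evaluation.
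Discrete Appl. Math. \textbf{156}, 2070--2078 (2008)

\end{thebibliography}
\end{document}
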